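\documentclass[11pt, onecolumn]{IEEEtran}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\newcommand{\enc}[1]{\langle #1\rangle}

\begin{document}

\title{Minimum Proof Size of Pairing-Based SNARKs without Random Oracles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how many group elements a pairing-based succinct argument for NP needs when no random oracle is available. In 2016, Groth gave an argument with three elements, proved that asymmetric groups require at least two, and asked which bound is tight. We show that the answer is two. Our proof consists of one element of each source group and is verified with a single pairing. The argument is perfectly complete, perfectly zero-knowledge, and adaptively knowledge sound in the generic bilinear group model. Its reference string has quadratic size and serves all circuits up to a given size. The construction rests on a lemma that identifies the witnesses of a statement with the factorizations of one polynomial inside a fixed linear space. We also show that, under the short integer solution assumption, the reference string can be made linear in the circuit size.
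\end{abstract}

\section{Introduction}

A succinct non-interactive argument of knowledge (SNARK) lets a prover show, with one short message, that it knows an input satisfying a circuit. The shortest known publicly verifiable SNARKs use groups $\G_1,\G_2,\G_T$ with a bilinear pairing $\G_1\times\G_2\to\G_T$. A trusted setup publishes a reference string of group elements, the prover sends a few linear combinations of them, and the verifier checks pairing product equations. How few elements can such a proof contain?

The first argument of constant size had 42 elements~\cite{Groth10}. This number was reduced to 8 in~\cite{Pinocchio}, building on~\cite{GGPR}, and to 4 in~\cite{DFGK}. Groth~\cite{Groth16} then gave the widely deployed argument with two elements of $\G_1$ and one of $\G_2$, and proved it secure in the generic group model. He also proved a converse. In asymmetric groups, an argument of this type for a hard language must contain an element of each source group. He left open whether one element of each suffices.

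Two elements have been reached in other models. Groth observed that they suffice with a symmetric pairing~\cite{Groth16}, but that construction multiplies a proof element by itself, which asymmetric groups do not allow. If the verifier may also hash the proof with a random oracle, the converse no longer applies. In that model, Polymath~\cite{Polymath} and Pari~\cite{Pari} use elements of $\G_1$ together with field elements, and Arnon, Dujmovic and Yogev~\cite{ADY} recently obtained a proof of exactly two elements of $\G_1$. Their proof is shorter in bits than any proof containing an element of $\G_2$ on the usual curves. For asymmetric groups without a random oracle, to our knowledge, three elements has remained the best result.

In this paper we close the gap. We construct a zero-knowledge SNARK for Boolean circuit satisfiability in which the proof is a pair $(\pi_1,\pi_2)\in\G_1\times\G_2$ and the verifier checks
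\[
e(\pi_1,\pi_2)=T_{\vec x},
\]
where $T_{\vec x}$ depends only on the verification key and the statement $\vec x$. Security holds in the generic group model, as in~\cite{Groth16}, with no further assumption. Compared with~\cite{Groth16}, the proof shrinks from three elements to two, verification takes one pairing instead of three, and the setup no longer depends on the circuit. The price is that the reference string and the prover's work are quadratic in the circuit size.

The main tool is what we call the Factorization Lemma. A generic prover who satisfies the equation above has written a known polynomial as a product of two polynomials, each in the span of the reference string. We choose the polynomial so that its irreducible factors are public, with one factor for each bit of an assignment to the circuit. Factoring it is therefore easy, and the prover's task is to divide the factors between the two sides. We omit from the reference string a range of monomials whose coefficients record the violated constraints. A division is then available to the prover exactly when it describes a satisfying assignment.

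The lemma applies to any system of linear equations in $0/1$ unknowns, and the cost is the number of equations times the number of unknowns. As a second application, we compress the equations with a random matrix. Under the short integer solution (SIS) assumption, this makes the reference string linear in the circuit size.

{\bf Other Related Results.}
Linear proofs were introduced as an abstraction of pairing-based arguments in~\cite{BCIOP}, and we use the split version from~\cite{Groth16}. A circuit-independent reference string of quadratic size, with three-element proofs, appears in~\cite{GKMMM}. Two-element arguments with a designated verifier and inverse-polynomial soundness error are given in~\cite{BIOW}. Several ingredients of our construction have been used before. Omitting powers from a reference string to force coefficients to vanish is a device of~\cite{BGW,Groth10}. Subsets are represented by divisors of a polynomial in the accumulators of~\cite{Nguyen}. Subset-sum problems are encoded in the coefficients of a product of polynomials in hardness proofs for Reed--Solomon decoding~\cite{GGG}. The linear description of a NAND gate is from~\cite{GOS,DFGK}.

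{\bf Notation.} Arrows mark vectors and calligraphic letters mark sets. We write $\F$ for the field of prime order $p$, and $\F^*=\F\setminus\{0\}$. The letters $X,Y,Z$ are indeterminates. Groups are written additively, and $\tilde O$ hides logarithmic factors.

\section{System Model \& Main Results}\label{sec:model}

Let $C$ be a circuit of two-input NAND gates with a public input $\vec x\in\{0,1\}^\ell$ and a private input $\vec u$. Its size is the number of inputs plus the number of gates, and $s$ denotes an upper bound on the size. We call $\vec x$ the statement, and we call $\vec u$ a witness if $C(\vec x,\vec u)=1$. Throughout, $p\ge 4s+6$, and ``polynomial time'' refers to $s$ and $\log p$.

The groups $\G_1,\G_2,\G_T$ have order $p$. We write $[a]_j$ for $a$ times a fixed generator of $\G_j$, so that $e([a]_1,[b]_2)=[ab]_T$. A prover can form linear combinations within each source group, and a verifier can test bilinear relations between the two. The following definition from~\cite{Groth16} describes this at the level of discrete logarithms.

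\begin{definition}\label{def:split}
A \emph{split linear proof} of length $k_1+k_2$ consists of three polynomial-time algorithms, each of which is given $p$ and $C$.
\begin{itemize}
\item The setup samples vectors $\vec\sigma_1\in\F^{N_1}$ and $\vec\sigma_2\in\F^{N_2}$, each with first entry $1$.
\item The prover, given $(\vec x,\vec u)$ but not $\vec\sigma_1,\vec\sigma_2$, samples matrices $\Pi_j\in\F^{k_j\times N_j}$. The proof is $(\Pi_1\vec\sigma_1,\Pi_2\vec\sigma_2)$.
\item The verifier, given $\vec x$, deterministically computes a list of bilinear forms. It accepts if all of them vanish on the pair of vectors $(\vec\sigma_1,\Pi_1\vec\sigma_1)$ and $(\vec\sigma_2,\Pi_2\vec\sigma_2)$.
\end{itemize}
A proof made from a witness must always be accepted. The \emph{soundness error} is at most $\epsilon$ if, for every $\vec x$ without a witness, every fixed pair $(\Pi_1,\Pi_2)$ is accepted with probability at most $\epsilon$. The \emph{knowledge error} is at most $\epsilon$ if a witness can be computed in polynomial time from every fixed pair that is accepted with probability greater than $\epsilon$.
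\end{definition}

Let $L^*$ be the smallest length of a split linear proof for all circuits with soundness error $s^{O(1)}/p$. The results of~\cite{Groth16} leave the possibilities $L^*=2$ and $L^*=3$. Our first result, proved in Section~\ref{sec:split}, decides between them.

\begin{theorem}\label{thm:split}
Circuit satisfiability has a split linear proof with $k_1=k_2=1$, one verification equation, and knowledge error $O(s^2/p)$. Hence, unless $\mathrm{NP}\subseteq\mathrm{coRP}$,
\begin{equation}
L^*=2.
\end{equation}
\end{theorem}

We next describe arguments in the groups themselves. A \emph{universal argument} has a setup that is given only the groups and $s$, and outputs a reference string and a trapdoor. Anyone can then preprocess a circuit $C$, without secrets, into an \emph{index} whose validity is publicly checkable. The verification key is a deterministic function of the reference string, the circuit and the index. The argument is \emph{perfectly complete} if honest proofs are always accepted. It is \emph{perfectly zero-knowledge} if, for every reference string and every valid index, a simulator with the trapdoor but no witness reproduces exactly the distribution of an honest proof.

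A \emph{generic adversary}~\cite{Shoup,Maurer} sees group elements only through handles. The handles of each group are numbered in order of first appearance, so equal elements have equal handles. In one query, the adversary may request a linear combination of two elements of a group, a pairing, or a fresh uniform nonzero element. We also allow it to turn $[a]_1$ into $[a]_2$ and back, so that security does not rely on the asymmetry of the groups.

\begin{definition}\label{def:ks}
A generic adversary receives the reference string, makes $q$ queries, and outputs a circuit of size at most $s$, a valid index, a statement and a proof. An extractor reads these queries, their answers and the output, and runs in time polynomial in $q$, $s$ and $\log p$. The \emph{adaptive knowledge error} is the probability that the proof is accepted and the extractor does not return a witness.
\end{definition}

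The following theorem, proved in Section~\ref{sec:snark}, answers Groth's question.

\begin{theorem}\label{thm:snark}
There is a perfectly complete, perfectly zero-knowledge universal argument for circuits of size at most $s$ with the following properties.
\begin{enumerate}
\item A proof is one element of $\G_1$ and one element of $\G_2$.
\item The verification key is $\ell+1$ elements of $\G_T$. Verification takes one pairing and at most $\ell$ additions in $\G_T$.
\item The reference string has $O(s^2)$ group elements. Preprocessing takes expected polynomial time. Proving takes $\tilde O(s^2)$ field operations and $O(s^2)$ scalar multiplications.
\item Every generic adversary with $q$ queries, whatever its running time, has adaptive knowledge error $O\big(s^2(q+s^2)^2/p\big)$.
\end{enumerate}
\end{theorem}

Both theorems rest on one lemma, which needs some notation. Fix a matrix $M\in\F^{m\times n}$ with columns $\vec a_1,\dots,\vec a_n$. Let $\mathcal I$ be the ideal $(X^{2m},Y,Z)$ of $\F[X,Y,Z]$, and let
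\begin{equation}
\mathcal W=\{A\in\F[X,Y,Z]:\ \deg_Y A\le 1,\ \ A \text{ is congruent to a constant modulo }\mathcal I\}.
\end{equation}
Equivalently, $\mathcal W$ is spanned by all monomials of degree at most one in $Y$ other than $X,X^2,\dots,X^{2m-1}$. We encode $\vec v\in\F^m$ as the polynomial
\begin{equation}
\enc{\vec v}=1+\sum_{j=1}^{m}v_jX^{m+j-1}.
\end{equation}
A \emph{factor list} for $M$ is a list of irreducible polynomials $f_1,\dots,f_n\in\F[X,Z]$ with $f_i\equiv\enc{\vec a_i}\pmod{\mathcal I}$. Given such a list and $\vec b\in\F^m$, put
\begin{equation}\label{eq:Gamma}
\Phi=\prod_{i=1}^n f_i,\qquad \Gamma_{\vec b}=Y\big(Y+\enc{-\vec b}\big)\Phi .
\end{equation}

\begin{lemma}\label{lem:key}
{\bf (Factorization Lemma)} For $r\in\F^*$ and $\vec w\in\{0,1\}^n$, let
\begin{equation}\label{eq:AB}
A_{r,\vec w}=r\big(Y+\enc{-\vec b}\big)\prod_{i:\,w_i=1}f_i,\qquad
B_{r,\vec w}=r^{-1}Y\prod_{i:\,w_i=0}f_i .
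\end{equation}
\begin{enumerate}
\item[(a)] If $M\vec w=\vec b$, then $A_{r,\vec w}$ and $B_{r,\vec w}$ lie in $\mathcal W$, and their product is $\Gamma_{\vec b}$.
\item[(b)] If $A,B\in\mathcal W$ and $AB=\Gamma_{\vec b}$, then $\{A,B\}=\{A_{r,\vec w},B_{r,\vec w}\}$ for some $r$ and some $\vec w$ with $M\vec w=\vec b$. Such a $\vec w$ can be computed in polynomial time from $\vec b$ and the coefficient arrays of $A$, $B$ and the $f_i$.
\end{enumerate}
\end{lemma}

\begin{remark}
The case $m=1$ is ordinary subset sum, with weights $a_i$ and target $b$. Take $f_i=Z+1+a_iX$. The only excluded monomial is $X$, and its coefficient in $A_{r,\vec w}$ is $r(\sum_i a_iw_i-b)$.
\end{remark}

\begin{remark}
The variable $Y$ serves two purposes. It makes the factor $Y+\enc{-\vec b}$ irreducible for every $\vec b$, while keeping $\Gamma_{\vec b}$ affine in $\vec b$. The bound on the degree in $Y$ also rules out the trivial factorization $1\cdot\Gamma_{\vec b}$.
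\end{remark}

\section{Proof of Theorem~\ref{thm:split}}\label{sec:split}

We give the construction, then recall the matching lower bound, and finally prove Lemma~\ref{lem:key}.

\subsection{Achievability}

The first step is to write the circuit as a linear system in $0/1$ unknowns.

\begin{lemma}\label{lem:circuit}
Let $m=s+1$ and $n=2s$. From a circuit $C$ of size at most $s$, one can compute in polynomial time a matrix $M\in\mathbb Z^{m\times n}$ and an affine map $\vec x\mapsto\vec b(\vec x)\in\mathbb Z^m$ such that the following hold for all $\vec x\in\{0,1\}^\ell$.
\begin{enumerate}
\item[(a)] Witnesses for $\vec x$ and solutions $\vec w\in\{0,1\}^n$ of $M\vec w=\vec b(\vec x)$ can be computed from each other in polynomial time.
\item[(b)] For every $\vec w\in\{0,1\}^n$, all entries of $M\vec w-\vec b(\vec x)$ have absolute value at most $3$. In particular, the system has the same $0/1$ solutions over $\mathbb Z$ and over $\F$.
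\end{enumerate}
\end{lemma}

\begin{proof}
Take one unknown for each input and each gate output, and one extra unknown for each gate. For a gate with inputs $w_a,w_b$, output $w_c$ and extra unknown $w_d$, impose
\begin{equation}\label{eq:nand}
w_a+w_b+2w_c-w_d=2 .
\end{equation}
If $w_c=1$, some $w_d\in\{0,1\}$ satisfies~\eqref{eq:nand} exactly when $w_a+w_b\le1$. If $w_c=0$, this happens exactly when $w_a=w_b=1$. So~\eqref{eq:nand} expresses the NAND gate. Add one equation setting the output of $C$ to $1$, and $\ell$ equations setting the public inputs to $\vec x$. There are at most $2s$ unknowns and $s+1$ equations, and we pad with zero columns and rows. This proves (a). For (b), the difference of the two sides lies in $[-3,2]$ for~\eqref{eq:nand}, and in $[-1,1]$ for the other equations.
\end{proof}

We now regard $M$ and $\vec b=\vec b(\vec x)$ as defined over $\F$, and use the factor list
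\begin{equation}\label{eq:explicit}
f_i=Z+\enc{\vec a_i},\qquad i=1,\dots,n .
\end{equation}
Each $f_i$ is monic of degree one in $Z$, and hence irreducible. Put
\begin{equation}\label{eq:D}
d=4m+2,\qquad D=nd+2m .
\end{equation}
(A smaller $d$ would do here, but this value is needed in Section~\ref{sec:snark}.) Let $\mathcal S$ be the set of monomials in $\mathcal W$ of degree at most $D$ in $X$ and at most $n$ in $Z$, listed with $1$ first. Let $\mathcal V$ be their span. Thus $\mathcal V$ consists of the members of $\mathcal W$ that obey these two degree bounds. We have $D=O(s^2)$ and $|\mathcal S|=O(s^3)$.

The setup draws $\vec\tau$ uniformly from $(\F^*)^3$ and sets $\vec\sigma_1=\vec\sigma_2=(\mu(\vec\tau))_{\mu\in\mathcal S}$. A matrix with one row is then the coefficient vector of a polynomial in $\mathcal V$, and the corresponding proof element is the value of that polynomial at $\vec\tau$.

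The prover converts its witness into a solution $\vec w$, draws $r\in\F^*$, and uses $A_{r,\vec w}$ and $B_{r,\vec w}$. These lie in $\mathcal W$ by Lemma~\ref{lem:key}(a), and they obey the degree bounds, so they lie in $\mathcal V$.

The verifier accepts a proof $(\pi_1,\pi_2)$ if
\begin{equation}\label{eq:test}
\pi_1\pi_2=\Gamma_{\vec b}(\vec\tau).
\end{equation}
This test has the form required by Definition~\ref{def:split}, because
\begin{equation}\label{eq:twoterms}
\Gamma_{\vec b}=(Y\Phi)\cdot Y+\big(Y\enc{-\vec b}\Phi\big)\cdot 1,
\end{equation}
and the four polynomials on the right lie in $\mathcal V$ and can be computed from $p$, $C$ and $\vec x$. Honest proofs are accepted by Lemma~\ref{lem:key}(a).

Now fix any pair $(\Pi_1,\Pi_2)$, and let $A,B\in\mathcal V$ be the corresponding polynomials. The polynomial $AB-\Gamma_{\vec b}$ has total degree at most $2(D+n+1)$. If it is nonzero, then by the Schwartz--Zippel lemma~\eqref{eq:test} holds with probability at most
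\[
\frac{2(D+n+1)}{p-1}=O(s^2/p).
\]
If it is zero, Lemma~\ref{lem:key}(b) gives a solution $\vec w$, and Lemma~\ref{lem:circuit} turns it into a witness. This proves the first assertion of Theorem~\ref{thm:split}, and so $L^*\le2$.

\subsection{Converse}

The lower bound is due to Groth~\cite{Groth16}. We include a version of his argument for completeness. A split linear proof of length less than two has $k_1=0$ or $k_2=0$, and by symmetry we assume $k_2=0$. We show how to decide whether $\vec x$ has a witness.

Choose a prime $p=s^{O(1)}$ large enough that the soundness error is at most $\frac12$. For a given output of the setup, the verification equations are affine in the $K=k_1N_1$ entries of $\Pi_1$. Run the setup $t=4(K+1)$ times independently, and answer ``yes'' if all the resulting equations have a common solution. If $\vec x$ has a witness, the honest matrix is such a solution.

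Suppose that $\vec x$ has no witness. Let $\mathcal E_i\subseteq\F^{K+1}$ be the span of the coefficient vectors of the equations from the first $i$ runs, with $\mathcal E_0=\{0\}$. Call $i$ \emph{idle} if the equations from the first $i-1$ runs are solvable and $\mathcal E_i=\mathcal E_{i-1}$. Condition on the first $i-1$ runs and fix a solution of their equations, if there is one. When $i$ is idle, this fixed solution is accepted in run $i$. Hence each $i$ is idle with probability at most $\frac12$.

On the other hand, $\dim\mathcal E_i$ increases at most $K+1$ times. So if the answer is ``yes'', at least $\frac34t$ indices are idle. By Markov's inequality this has probability at most $\frac23$. Therefore circuit satisfiability is in coRP, which completes the proof of Theorem~\ref{thm:split}, given Lemma~\ref{lem:key}. \hfill$\blacksquare$

\subsection{Proof of Lemma~\ref{lem:key}}

Every nonconstant term of $\enc{\vec v}$ is divisible by $X^m$, so
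\[
\enc{\vec v}\,\enc{\vec v\,'}\equiv\enc{\vec v+\vec v\,'}\pmod{\mathcal I}.
\]
Since $Y\in\mathcal I$ and $f_i\equiv\enc{\vec a_i}$, it follows that for all $r$ and $\vec w$,
\begin{equation}
A_{r,\vec w}\equiv r\,\enc{M\vec w-\vec b},\qquad B_{r,\vec w}\equiv0\pmod{\mathcal I}.
\end{equation}
Both polynomials have degree one in $Y$, and $1,X,\dots,X^{2m-1}$ are linearly independent modulo $\mathcal I$. Therefore $B_{r,\vec w}$ always lies in $\mathcal W$, and
\begin{equation}\label{eq:iff}
A_{r,\vec w}\in\mathcal W\iff M\vec w=\vec b .
\end{equation}
The identity $A_{r,\vec w}B_{r,\vec w}=\Gamma_{\vec b}$ is immediate from~\eqref{eq:Gamma} and~\eqref{eq:AB}. This proves (a).

For (b), note that $Y$ and $Y+\enc{-\vec b}$ are monic of degree one in $Y$, and hence irreducible. They are distinct because $\enc{-\vec b}$ has constant term $1$. Each $f_i$ remains irreducible in $\F[X,Y,Z]$. Thus~\eqref{eq:Gamma} is a factorization of $\Gamma_{\vec b}$ into $n+2$ irreducibles. By unique factorization, $A$ and $B$ are, up to reciprocal constants, the products of two complementary sublists of these factors.

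Neither $A$ nor $B$ has degree two in $Y$, so $Y$ and $Y+\enc{-\vec b}$ belong to different sublists. After exchanging $A$ and $B$ if necessary, we have $A=A_{r,\vec w}$ and $B=B_{r,\vec w}$ for some $r$ and $\vec w$. Since $A\in\mathcal W$, \eqref{eq:iff} gives $M\vec w=\vec b$.

To compute $\vec w$, find which of $A,B$ is divisible by $Y+\enc{-\vec b}$, and let $P$ be the quotient. For $i=1,\dots,n$ in turn, if $f_i$ divides $P$, set $w_i=1$ and replace $P$ by $P/f_i$. Otherwise set $w_i=0$. Each divisibility test is a linear system in the coefficients of the quotient. No irreducible divides $P$ more often than it occurs, up to scalars, in the list, so $P$ ends as a nonzero constant $r$. The polynomial we started from is therefore $A_{r,\vec w}$, and~\eqref{eq:iff} applies to this $\vec w$. \hfill$\blacksquare$

\section{Proof of Theorem~\ref{thm:snark}}\label{sec:snark}

The list~\eqref{eq:explicit} leads to a reference string of cubic size. We save a factor of $s$ by removing the variable $Z$. Let $m,n,M,\vec b(\vec x)$ be as in Lemma~\ref{lem:circuit}, and let $d,D$ be as in~\eqref{eq:D}. The next lemma is a standard consequence of Weil's bound, and is proved in Appendix~\ref{app:weil}.

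\begin{lemma}\label{lem:weil}
Let $d=4m+2\le p$ and $\vec a\in\F^m$. Among the monic polynomials in $\F[X]$ of degree $d$ that are congruent to $\enc{\vec a}$ modulo $X^{2m}$, a fraction at least $\frac1{2d}$ are irreducible.
\end{lemma}

\subsection{The Argument}

Let $\mathcal V_0$ be the span of the monomials of $\mathcal S$ that do not involve $Z$, namely
\begin{equation}
\mathcal S_0=\{1\}\cup\{X^i:\ 2m\le i\le D\}\cup\{YX^i:\ 0\le i\le D\}.
\end{equation}
There are at most $2D+1$ of them, and each has degree at most $D+1$.

{\bf Setup.} Draw the trapdoor $\vec\tau=(\alpha,\beta)$ uniformly from $(\F^*)^2$. Publish $[\mu(\vec\tau)]_1$ and $[\mu(\vec\tau)]_2$ for all $\mu\in\mathcal S_0$. From these, anyone can compute $[P(\vec\tau)]_j$ for $P\in\mathcal V_0$ and $j\in\{1,2\}$.

{\bf Preprocessing.} A valid index for $C$ is a factor list for $M$ whose members are monic polynomials in $\F[X]$ of degree $d$. Irreducibility can be tested in deterministic polynomial time~\cite{Rabin}, so validity is publicly checkable. By Lemma~\ref{lem:weil}, each $f_i$ can be found with at most $2d$ random trials on average.

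Since $\enc{-\vec b(\vec x)}$ is affine in $\vec x$, we can write it as $c_0+\sum_{j=1}^\ell x_jc_j$, where $c_j\in\F[X]$ has degree less than $2m$. The polynomials $Y$, $Y\Phi$ and $Yc_j\Phi$ lie in $\mathcal V_0$. The verification key is
\begin{align*}
T_0&=e\big([(Y\Phi)(\vec\tau)]_1,[\beta]_2\big)+e\big([(Yc_0\Phi)(\vec\tau)]_1,[1]_2\big),\\
T_j&=e\big([(Yc_j\Phi)(\vec\tau)]_1,[1]_2\big),\qquad j=1,\dots,\ell .
\end{align*}

{\bf Proving.} Convert the witness into a solution $\vec w$, draw $r$ uniformly from $\F^*$, and send
\[
\pi_1=[A_{r,\vec w}(\vec\tau)]_1,\qquad \pi_2=[B_{r,\vec w}(\vec\tau)]_2 .
\]
Both polynomials lie in $\mathcal W$ by Lemma~\ref{lem:key}(a), do not involve $Z$, and have degree at most $D$ in $X$. So they lie in $\mathcal V_0$, and the proof can be computed from the reference string.

{\bf Verification.} Accept if
\begin{equation}\label{eq:verify}
e(\pi_1,\pi_2)=T_0+\sum_{j=1}^{\ell}x_jT_j .
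\end{equation}

The prover finds the coefficients of its two polynomials with a product tree in $\tilde O(D)$ field operations, and then performs $O(D)$ scalar multiplications. Since $D=O(s^2)$, properties 1)--3) follow.

\subsection{Completeness and Zero Knowledge}

By~\eqref{eq:twoterms}, the right side of~\eqref{eq:verify} is $[\gamma]_T$, where $\gamma=\Gamma_{\vec b(\vec x)}(\vec\tau)$. Perfect completeness now follows from Lemma~\ref{lem:key}(a).

Each $f_i$ is irreducible of degree $d\ge2$, so it has no root in $\F$. Also $\beta\ne0$. Hence, for every trapdoor, every valid index and every witness,
\[
B_{r,\vec w}(\vec\tau)=r^{-1}\beta\prod_{i:\,w_i=0}f_i(\alpha)
\]
is uniform on $\F^*$. An honest proof is therefore distributed as $([\gamma/t]_1,[t]_2)$ with $t$ uniform on $\F^*$. A simulator that knows $\vec\tau$ can compute $\gamma$ and sample this distribution.

\subsection{Knowledge Soundness}

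The following lemma passes from group elements to polynomials. It is proved in Appendix~\ref{app:generic} by the usual generic group argument.

\begin{lemma}\label{lem:generic}
Suppose that a generic adversary receives the reference string and any auxiliary input independent of $\vec\tau$, and makes $q$ queries. Suppose that it outputs a nonzero $\Gamma\in\F[X,Y]$ of degree at most $D$, and handles of $\pi_1\in\G_1$ and $\pi_2\in\G_2$. From its queries, their answers and its output, one can compute polynomials $A,B$ in time polynomial in $q$, $D$ and $\log p$ such that, except with probability
\begin{equation}\label{eq:epsgen}
\epsilon_{\mathrm{gen}}=\frac{(q+4D+2)^2(D+1)}{p-1},
\end{equation}
the equation $e(\pi_1,\pi_2)=[\Gamma(\vec\tau)]_T$ implies that $A,B\in\mathcal V_0$ and $AB=\Gamma$.
\end{lemma}

Consider an adversary as in Definition~\ref{def:ks}. Its circuit, index and statement determine $\Gamma=\Gamma_{\vec b(\vec x)}$, which is nonzero and has degree at most $1+(2m-1)+nd=D$. The extractor computes $A$ and $B$ by Lemma~\ref{lem:generic}. Except with probability $\epsilon_{\mathrm{gen}}$, acceptance implies that $A,B\in\mathcal W$ and $AB=\Gamma_{\vec b(\vec x)}$. Since the index is valid, Lemma~\ref{lem:key}(b) yields $\vec w\in\{0,1\}^n$ with $M\vec w=\vec b(\vec x)$. Lemma~\ref{lem:circuit} then yields a witness. Substituting $D=O(s^2)$ in~\eqref{eq:epsgen} gives property 4). \hfill$\blacksquare$

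\section{Two-Element Arguments with a Linear Reference String}\label{sec:sis}

The size of the reference string is proportional to $mn$, and Lemmas~\ref{lem:key}, \ref{lem:weil} and~\ref{lem:generic} hold for any number of rows. We can therefore shorten it by hashing the equations with Ajtai's function~\cite{Ajtai}. For $k\le m$, the problem $\mathrm{SIS}(k,m,p)$ is as follows. Given a uniform matrix $H\in\F^{k\times m}$, find a nonzero $\vec\delta\in\{-3,\dots,3\}^m$ with $H\vec\delta=0$ over $\F$.

\begin{theorem}\label{thm:sis}
For $1\le k\le s+1$, there is a perfectly complete, perfectly zero-knowledge universal argument with properties 1) and 2) of Theorem~\ref{thm:snark}. Its reference string has $O(ks)$ group and field elements. Proving takes $\tilde O(ks)$ field operations and $O(ks)$ scalar multiplications. A generic adversary with $q$ queries and running time $t$ has adaptive knowledge error at most
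\begin{equation}
O\big(ks(q+ks)^2/p\big)+\epsilon_{\mathrm{SIS}},
\end{equation}
where $\epsilon_{\mathrm{SIS}}$ is the success probability of an algorithm for $\mathrm{SIS}(k,s+1,p)$ with running time $t+\mathrm{poly}(q,s,\log p)$.
\end{theorem}

\begin{proof}
Add a uniform matrix $H\in\F^{k\times(s+1)}$ to the reference string. Run the argument of Section~\ref{sec:snark} with $k$, $HM$ and $H\vec b(\vec x)$ in place of $m$, $M$ and $\vec b(\vec x)$. Now $d=4k+2\le p$ and $D=O(ks)$, which gives the stated costs. Every solution of the original system solves the new one, and $H\vec b(\vec x)$ is affine in $\vec x$. So the proofs of completeness and zero knowledge are unchanged.

Since $H$ is independent of $\vec\tau$, Lemma~\ref{lem:generic} applies. Except with probability $\epsilon_{\mathrm{gen}}$, an accepted proof gives the extractor some $\vec w\in\{0,1\}^n$ with $H\vec\delta=0$, where $\vec\delta=M\vec w-\vec b(\vec x)$ is computed over $\mathbb Z$. If $\vec\delta=0$, then $\vec w$ gives a witness. Otherwise, by Lemma~\ref{lem:circuit}(b), $\vec\delta$ solves the SIS instance $H$.

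An algorithm that is given $H$ can run this whole experiment. It draws $\vec\tau$ itself, represents group elements by their discrete logarithms, runs the adversary and the extractor, and outputs $\vec\delta$. Hence the second case has probability at most $\epsilon_{\mathrm{SIS}}$.
\end{proof}

In particular, suppose that SIS with polynomially many columns is hard for some $k$ that depends only on the security parameter. Then the reference string is linear in the circuit size, and the prover's work is quasi-linear.

\begin{remark}
Some compression is possible without an assumption. Let $h=\lfloor\log_4p\rfloor$, divide the equations into blocks of at most $h$, and let each row of $H$ apply the weights $1,4,\dots,4^{h-1}$ to one block. A nonzero block with entries in $\{-3,\dots,3\}$ has a nonzero weighted sum of absolute value at most $4^h-1<p$. So this $H$ has no SIS solution, and the reference string in Theorem~\ref{thm:snark} can be reduced to $O(s+s^2/\log p)$ elements.
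\end{remark}

\section{Concluding Remarks and Future Directions}

We have shown that one element of each source group, checked with one pairing, suffices for a zero-knowledge SNARK for NP in the generic bilinear group model. This matches the lower bound of~\cite{Groth16}. The witness is carried by the way in which the irreducible factors of a public polynomial are divided between the two proof elements.

We make no claim of practical efficiency. The witness must be written in bits, so arithmetic circuits over $\F$ incur an overhead polynomial in $\log p$. The long sequence of powers in the reference string also affects concrete security, as~\eqref{eq:epsgen} reflects and as is known from~\cite{Cheon}. The main remaining question is whether two elements and a linear reference string can be achieved together in the generic group model alone. Theorem~\ref{thm:sis} achieves this only with an additional assumption.

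Two other questions seem natural. First, the converse does not cover symmetric pairings, where a single proof element can be paired with itself, and we do not know whether one element suffices there. Second, the reference string of Theorem~\ref{thm:snark} consists of monomials, so it can be rerandomized as in~\cite{GKMMM}. We have not analyzed soundness under adversarial updates.

\appendices

\section{Proof of Lemma~\ref{lem:weil}}\label{app:weil}

Put $L=2m$, so that $d=2L+2$. For monic $f\in\F[X]$, let $\Lambda(f)=\deg P$ if $f$ is a power of a monic irreducible $P$, and let $\Lambda(f)=0$ otherwise. All sums over $f$ below run over monic polynomials of degree $d$. We use two known facts~\cite[Chapters 2 and 4]{Rosen}. The first is $\sum_f\Lambda(f)=p^d$. The second is Weil's bound, which states that every nontrivial Dirichlet character $\chi$ modulo a polynomial of degree $L$ satisfies
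\[
\Big|\sum_f\Lambda(f)\chi(f)\Big|\le(L-1)p^{d/2}.
\]

The unit group modulo $X^L$ has order $(p-1)p^{L-1}$ and contains $\enc{\vec a}$. For the trivial character, the sum above equals $p^d-1$, since only $f=X^d$ is lost. Orthogonality of characters gives
\[
\sum_{f\equiv\enc{\vec a}\ (\mathrm{mod}\ X^L)}\Lambda(f)\ \ge\ \frac{p^d-1}{(p-1)p^{L-1}}-(L-1)p^{d/2}\ \ge\ p^{d-L}-(L-1)p^{d/2}.
\]
There are at most $p^j/j$ monic irreducibles of degree $j$. So proper powers contribute at most $\sum_{j=1}^{d/2}p^j\le2p^{d/2}$ to the left side. If $N$ is the number of monic irreducibles of degree $d$ in the residue class, then
\[
dN\ \ge\ p^{d-L}-(L+1)p^{d/2}\ =\ p^{d-L}\Big(1-\frac{L+1}{p}\Big)\ \ge\ \frac12\,p^{d-L},
\]
where we used $d/2=d-L-1$ and $p\ge2L+2$. The class contains exactly $p^{d-L}$ monic polynomials of degree $d$, and the lemma follows. \hfill$\blacksquare$

\section{Proof of Lemma~\ref{lem:generic}}\label{app:generic}

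Fix the adversary's coins and auxiliary input. Consider a symbolic experiment in which the oracle stores polynomials instead of group elements. The reference string is represented by the monomials in $\mathcal S_0$, and the $i$-th fresh random element by a new indeterminate $U_i$. Linear combinations act linearly, a pairing multiplies two polynomials, and a transfer between source groups copies a polynomial. Two entries of a group receive the same handle exactly when their polynomials are equal.

This experiment does not depend on $\vec\tau$ or on the values of the fresh elements. It produces at most $Q=q+4D+2$ polynomials. Those in the source groups lie in $\mathcal V_0+\mathrm{span}(U_1,\dots,U_q)$ and have degree at most $D+1$. Those in the target group have degree at most $2(D+1)$. Let $\Gamma$ be the output polynomial in this experiment, and let $A,B$ be the polynomials of the two output handles.

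Now draw the coordinates of $\vec\tau$ and the values of the $U_i$ independently and uniformly from $\F^*$. Call this point \emph{bad} if two distinct polynomials of the same group agree at it, or if $AB-\Gamma$ is a nonzero polynomial that vanishes at it. By the Schwartz--Zippel lemma and the union bound, the point is bad with probability at most
\[
\left(\binom Q2+1\right)\frac{2(D+1)}{p-1}\ \le\ \frac{Q^2(D+1)}{p-1}\ =\ \epsilon_{\mathrm{gen}} .
\]

Suppose that the point is not bad. By induction on the queries, the real oracle with these values returns the same handles as the symbolic one. So the adversary makes the same queries and gives the same output. The extractor assigns a polynomial to each handle at its first appearance, using the rules above, and thereby recovers $A$ and $B$. It needs to do this only for the source groups, where each polynomial has at most $2D+1+q$ terms.

If $e(\pi_1,\pi_2)=[\Gamma(\vec\tau)]_T$, then $AB-\Gamma$ vanishes at the point, and hence $AB=\Gamma$. Finally, $\Gamma$ is nonzero and has degree zero in every $U_i$. Degrees add under multiplication, so neither $A$ nor $B$ involves any $U_i$. Thus $A,B\in\mathcal V_0$. \hfill$\blacksquare$

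\end{document}
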